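# The coherent cohomological dimension of $\mathcal A_g$ is $g(g-1)/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complex Siegel modular variety of genus $g$ has coherent cohomological dimension $g(g-1)/2$, as conjectured. The best previous upper bound for general $g$ was $g(g+1)/2-2$. We also prove a vanishing theorem that extends Siegel's bound on the vanishing order of modular forms to all cohomological degrees below $g$.

## 1. Introduction

For a variety $X$, let $\operatorname{cd}X$ be the largest $i$ such that $H^i(X,\mathcal F)\neq0$ for some coherent algebraic sheaf $\mathcal F$. Throughout,
$$n=\frac{g(g+1)}2=\dim\mathcal A_g,\qquad q=n-g=\frac{g(g-1)}2 .$$

Atyam [At] treated genus 4 by an explicit affine stratification, and conjectured that $\operatorname{cd}\mathcal A_g=q$ in every genus and characteristic. Bruinier and Raum [BR2] showed that a bound $n-2$ on the affine covering number forces formal Siegel modular forms to converge, and verified that bound for $2\le g\le4$. Fan [Fa] proved $\operatorname{cd}\mathcal A_g\le n-2$ for all $g\ge2$ in characteristic zero, and records the value $q$ as conjectural. To my knowledge this is the best previous bound for general $g$. The following theorem lowers it by $g-2$, to the exact value.

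**Theorem 1.** *For every $g\ge1$ and every arithmetic subgroup $\Gamma\subset \mathrm{Sp}_{2g}(\mathbb Q)$,*
$$\operatorname{cd}(\Gamma\backslash\mathbb H_g)=g(g-1)/2 .$$
*For each $g$, also $\operatorname{cd}(\mathcal A_g\otimes\overline{\mathbb F}_p)=g(g-1)/2$ for all but finitely many primes $p$.*

Let $X_N^*$ be the Satake compactification at full level $N$, where $8\mid N$, and let $\omega$ be the Hodge line bundle. Let $\mathcal I_m$ be the ideal of germs whose Fourier expansions at the boundary involve only quadratic forms of minimum at least $m$.

**Theorem 2.** *(a) There is a constant $C$, depending only on $g$, such that*
$$H^i(X_N^*,\omega^k\otimes\mathcal I_m)=0\qquad\text{for } i<g,\quad m\ge C(|k|+1).$$
*(b) The boundary of the perfect cone compactification of level $N$ is $q$-ample. That is, for a Cartier multiple $B$ of the boundary and any coherent $\mathcal M$, we have $H^j(\mathcal M(lB))=0$ for $j>q$ and $l\gg0$.*

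The case $i=0$ of (a) is Siegel's classical bound.

**Corollary 3.** *Let $Y$ be a smooth projective compactification of $\Gamma\backslash\mathbb H_g$, with $\Gamma$ neat, and let $\widehat Y$ be its completion along the boundary. For every vector bundle $E$ on $Y$, the map $H^i(Y,E)\to H^i(\widehat Y,E)$ is bijective for $i<g-1$ and injective for $i=g-1$.*

Fan's theorem gives bijectivity for $i=0$ and injectivity for $i=1$.

**Method.** The starting point is an idea of Freitag and Salvati Manni [FSM, §1], who build on Igusa [Ig] and Knöller. They filter the local rings of the Satake compactification by a unimodular invariant of the Fourier index. They identify the graded pieces with spaces of theta functions by means of Poincaré series, and count dimensions of order $k^n$.

We globalize this, using the minimum of the index as the invariant. With operator-valued vanishing conditions, the graded pieces become sheaves of the same kind in genus $g-1$ (§3). Induction then bounds the cohomology of $\omega^{-k}$ above degree $q$ by $O(k^n)$. For formal Fourier–Jacobi series, such a count by theta decomposition appears in [BR1].

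In §4 the growth bound shows that the top cohomology is represented by a holonomic $\mathcal D$-module. Hecke correspondences force this module to be a flat bundle, and the Borel–Serre theorem bounds the degree. The comparison of coherent with de Rham dimension is in the spirit of Ogus [Og].

The finitely many remaining characteristics, and Fan's conjecture for other Shimura varieties, are not treated here.

## 2. Sheaves defined by Fourier conditions

Write $\mathbf e(x)=e^{2\pi ix}$. Let $\Lambda=\mathbb Z^{2g}$ have symplectic basis $e_i,f_i$. All levels $N$ are multiples of 8. Put $X_N=X_{g,N}=\Gamma(N)\backslash\mathbb H_g$.

The theta multiplier lifts $\Gamma(N)$ to a normal subgroup of $\mathrm{Mp}_{2g}(\mathbb Z)$, and $\omega^{1/2}$ is an ample line bundle on $X_N^*$. Weights $k$ lie in $\frac12\mathbb Z$, and $f|\gamma$ denotes the weight $k$ action. We use GAGA on projective varieties without comment.

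For $v\in\Lambda$ let $u_v(x)$ be the transvection $w\mapsto w+x\langle v,w\rangle v$. Connected unipotent groups are lifted canonically to the metaplectic group.

### Local structure

We use the following standard description [BB, Ig]. A point of $X_N^*$ is the $\Gamma(N)$-class of a pair $(V,\tau_0)$. Here $V\subset\Lambda_{\mathbb Q}$ is isotropic and $\tau_0$ lies in the Siegel space of $V^\perp/V$. The stabilizer of the pair is
$$\Gamma_V=\{\gamma\in\Gamma(N):\gamma V=V,\ \gamma=1\text{ on }V^\perp/V\}.$$

The point has a basis of neighbourhoods that meet $X_N$ in sets $\Gamma_V\backslash\Omega$. If $V=\langle e_{h+1},\dots,e_g\rangle$, then $\Omega\subset\mathbb H_g$ is defined by two conditions: the upper left $h\times h$ block of $Z$ is close to $\tau_0$, and the Schur complement of that block in $\operatorname{Im}Z$ has large minimum on nonzero integral vectors.

Germs of $\omega^k$ are $\Gamma_V$-invariant holomorphic functions on such sets $\Omega$. Boundedness at the cusps must be added only when $g=1$.

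Such a function has a Fourier expansion $f=\sum_Tf_T$, indexed by quadratic forms $T$ on $V$, where
$$f_T|u_v(x)=\mathbf e(T(v)x)f_T\qquad(v\in V\cap\Lambda).$$
We call $f_{v,t}=\sum_{T(v)=t}f_T$ the component of *$v$-index $t$*. Only $t\in N^{-1}\mathbb Z$ occur, and
$$(f|\gamma)_{v,t}=f_{\gamma v,t}|\gamma. \tag{1}$$

### The perfect cone compactification

Let $\pi:\overline X_N\to X_N^*$ be the perfect cone compactification, with reduced boundary $D_N$. We use these facts [AMRT; SB, §1].

* The components $D_v$ of $D_N$ correspond to the classes $\pm v \bmod N$ of primitive vectors. The order of $f$ along $D_v$ is $N\min\{t:f_{v,t}\neq0\}$.
* $D_N$ is $\mathbb Q$-Cartier, $-D_N$ is $\pi$-ample, and the canonical sheaf is $K=\omega^{g+1}(-D_N)$. The singularities are toric, hence klt and Cohen–Macaulay.
* The map $\rho:\overline X_N\to\overline X_8$ is finite, and $\rho^*D_8=(N/8)D_N$.

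### Vanishing data

A *datum* $c$ of genus $g$ and level $N$ consists of a finite-dimensional complex vector space $W$ and operators $c_v$ on $W$, one for each primitive $v\in\Lambda$, such that:

1. each $c_v$ is diagonalizable with positive real eigenvalues;
2. $c_v=c_w$ if $w\equiv\pm v \pmod N$;
3. $c_vc_w=c_wc_v$ if $\langle v,w\rangle=0$.

Its *spectrum* is the set of all eigenvalues of all the $c_v$. Write $W(c_v\le t)$ for the sum of the eigenspaces of $c_v$ with eigenvalue at most $t$.

A $W$-valued function $f$ *satisfies $c$ at $v$* if $f_{v,t}$ takes values in $W(c_v\le t)$ for every $t$. Let
$$\mathcal F_k(c)\subset\omega^k\otimes W$$
be the sheaf on $X_N^*$ whose germs at $(V,\tau_0)$ are those satisfying $c$ at every primitive $v\in V$.

This sheaf is coherent, since it is the direct image of a coherent sheaf on $\overline X_N$ defined by orders of vanishing along the $D_v$. For the constant scalar datum $m$ we have $\mathcal F_k(m)=\omega^k\otimes\mathcal I_m$.

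If $N\mid N_1$, the sheaf at level $N$ is the sheaf of $\Gamma(N)/\Gamma(N_1)$-invariants in the direct image of the sheaf at level $N_1$. So vanishing and injectivity statements in cohomology descend from level $N_1$ to level $N$.

## 3. The graded pieces

**Proposition 4.** *Let $g\ge2$, $m>0$, $R\ge1$ and $N^2>4R$. Let $c,c^+$ be data of level $N$ on $W$, with the spectrum of $c$ in $[m,Rm]$. Let $v$ be primitive. Suppose that $c_w^+=c_w$ for $w\not\equiv\pm v\pmod N$, and that*
$$c_v^+=c_v+p/N,$$
*where $p\ne0$ is an idempotent with $pc_v=c_vp=tp$ and $t\in N^{-1}\mathbb Z$.*

*Then there are a level $N'$, a finite morphism $\iota:X^*_{g-1,N'}\to X^*_{g,N}$, and a datum $c'$ of genus $g-1$ and level $N'$ with spectrum in $[m/(4R),Rm]$, such that*
$$\mathcal F_k(c)/\mathcal F_k(c^+)\quad\text{is a direct summand of}\quad\iota_*\mathcal F_{k-1/2}(c').$$

*Proof.* We may assume $v=e_g$. If $w\perp v$, then $p$ commutes with $c_w$: either $c_w=c_v$, or $c_w=c_w^+$ commutes with both $c_v$ and $c_v^+$. So these $c_w$ preserve $W_0=pW$.

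**Step 1: theta decomposition.** Let $\Lambda'=\langle e_i,f_i:i<g\rangle$, and write
$$Z=\begin{pmatrix}\tau&z\\ z^{\mathsf T}&\sigma\end{pmatrix},\qquad\tau\in\mathbb H_{g-1}.$$
For $y\in\Lambda'_{\mathbb R}$ let $\eta(y)$ be the map $w\mapsto w+\langle v,w\rangle y+\langle y,w\rangle v$. It does not move $\tau$. Direct multiplication gives
$$\eta(y)\eta(y')=\eta(y+y')\,u_v(\langle y,y'\rangle),\qquad u_{ay+bv}(x)=u_y(a^2x)\,\eta(abxy)\,u_v(b^2x).\tag{2}$$
The stabilizer $J$ of $v$ in $\Gamma(N)$ is generated by $\Gamma_{g-1}(N)$, $\eta(N\Lambda')$ and $u_v(N)$.

Let $\Theta$ be the span of the series
$$\theta_\mu(Z)=\sum_{\xi\in\mu+N\mathbb Z^{g-1}}\mathbf e\big(t(\xi^{\mathsf T}\tau\xi+2\xi^{\mathsf T}z+\sigma)\big),\qquad \mu\in(2tN)^{-1}\mathbb Z^{g-1}/N\mathbb Z^{g-1}.$$
After rescaling $z$ and $\sigma$, these are the usual theta series of integral index $tN^2$. We recall two classical facts (see [Zi]).

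* The space $\Theta$ is stable under $\mathrm{Mp}_{2g-2}(\mathbb Z)$ in weight $\frac12$, and some $\Gamma_{g-1}(N')$ acts trivially. We take $N'$ divisible by $4tN^2$, hence by $N$.
* A holomorphic function $\phi(\tau,z)\mathbf e(t\sigma)$ invariant under $\eta(N\Lambda')$ is uniquely of the form $\sum_\mu h_\mu(\tau)\theta_\mu(Z)$, with the $h_\mu$ holomorphic.

Put $W'=W_0\otimes\Theta$. To a $W'$-valued function $h=\sum h_\mu\otimes\theta_\mu$ of $\tau$ we attach the $W_0$-valued function $\Phi_h=\sum h_\mu\theta_\mu$.

For $y\in\Lambda'$ put $E_y\theta=\theta|\eta(y/(2tN))$. Then $E_{e_i}\theta_\mu=\mathbf e(\mu_i/N)\theta_\mu$, and $E_{f_i}$ permutes the $\theta_\mu$. By (2), each $E_y$ is an operator of finite order on $\Theta$ that depends only on $y\bmod N'$. Also $E_{-y}=E_y^{-1}$, and $E_y$ commutes with $E_{y'}$ if $y\perp y'$.

**Step 2: the new datum.** Let $y\in\Lambda'$ be primitive. Let $(a,b)$ run over coprime pairs of integers with $a\ge1$. The operators $c_{ay+bv}$ and $E_y$ on $W'$ commute. Consider a joint eigenspace, on which they act by $\lambda_{a,b}$ and $\mathbf e(\alpha/N)$ respectively. Define $c_y'$ on it to be the scalar
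$$\sup_{a,b}\ \frac{\lambda_{a,b}-t(a\alpha+b)^2}{a^2}.\tag{3}$$

The substitution $b\mapsto b-aN$ shows that (3) depends only on $\alpha\bmod N$. The substitution $b\mapsto-b$ gives $c'_{-y}=c'_y$. Periodicity modulo $N'$ and commutation for orthogonal vectors are inherited from $c$ and $E$.

The number (3) is at most $Rm$. By Dirichlet's approximation theorem there is a coprime pair with $a^2\le2R$ and $(a\alpha+b)^2\le1/(2R)$. Since $t\le Rm$, the number (3) is at least $(m-m/2)/(2R)=m/(4R)$. So $c'$ is a datum with the required spectrum.

**Step 3: comparison of conditions.** We claim that
$$h\text{ satisfies }c'\text{ at }y\iff\Phi_h\text{ satisfies }c\text{ at every }ay+bv.\tag{4}$$
Conjugating by $\mathrm{Mp}_{2g-2}(\mathbb Z)$, we may assume $y=e_1$. Decompose $h$ according to its $y$-index $s$ and the joint eigenspaces of Step 2.

Take a nonzero piece. It involves only $\theta_\mu$ with $\mu_1\equiv\alpha\pmod N$. In the corresponding part of $\Phi_h$, collect the terms with $\xi_1=\beta$, for $\beta\in\alpha+N\mathbb Z$. Each such collection is nonzero, by uniqueness of Fourier expansion in $z$. Its $(ay+bv)$-index is
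$$a^2s+t(a\beta+b)^2 .$$
Different pairs $(s,\beta)$ give different quadratic forms in $(a,b)$. Pieces with the same $(s,\beta)$ take values in different joint eigenspaces of $W_0$. So there is no cancellation.

The right side of (4) therefore says that, for every nonzero piece, $a^2s+t(a\beta+b)^2\ge\lambda_{a,b}$ for all $a,b,\beta$. By (3), this is the left side.

**Step 4: the coefficient map.** Define $\iota(V',\tau_0)=(V'\oplus\mathbb Qv,\tau_0)$. This is the usual boundary morphism, and it pulls $\omega$ back to $\omega$.

Its fibres are the orbits of $\Delta=\Gamma_{g-1}(N)/\Gamma_{g-1}(N')$. Indeed, suppose that $\gamma\in\Gamma(N)$ carries one such pair to another, whose subspace is $V$. Then $v$ and $\gamma v$ are primitive vectors of $V$, congruent modulo $N$. They are therefore equivalent under the level $N$ subgroup of $\mathrm{SL}(V\cap\Lambda)$. After multiplying $\gamma$ by an element of $\Gamma_V$, we have $\gamma\in J$, as required.

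The group $\Delta$ acts $\mathcal O$-linearly on $\iota_*\mathcal F_{k-1/2}(c')$ by $\Phi_{h\cdot\gamma}=\Phi_h|\gamma$. The conditions are preserved, by (1) and (4). The sheaf of invariants $\mathcal Q$ is a direct summand.

Let $f$ be a local section of $\mathcal F_k(c)$. The function $pf_{v,t}$ is $J$-invariant, so it equals $\Phi_h$ for a unique $h$. At a boundary point with $v\in V$, the function $pf_{v,t}$ still satisfies $c$ at all primitive $w\in V$, because $p$ commutes with $c_w$. By (4), $f\mapsto h$ defines a map
$$\psi:\mathcal F_k(c)\longrightarrow\mathcal Q .$$

This map is $\mathcal O$-linear, because $pf$ has no component of $v$-index less than $t$. Its kernel is $\mathcal F_k(c^+)$, because the only additional condition imposed by $c^+$ is $pf_{v,t}=0$.

**Step 5: surjectivity.** Replacing $k$ by $k+1$ tensors $\psi$ with $\omega$. So we may assume that $k>2g$ and that $\mathcal Q$ is globally generated. It suffices to lift the germ of a global section $h$ of $\mathcal Q$ at a point $(V,\tau_0)$ with $v\in V$.

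The function $\Phi=\Phi_h$ is holomorphic on $\mathbb H_g$ and $J$-invariant. Form the Poincaré series
$$P=\sum_{\gamma\in(J\cap\Gamma_V)\backslash\Gamma_V}\Phi|\gamma .$$

We first check convergence. Put $r=\det\operatorname{Im}Z/\det\operatorname{Im}\tau$. For $\tau$ in a Siegel set, $|\theta_\mu(Z)|\ll e^{-2\pi tr}$. The components of $h$ are cusp forms, so
$$|\Phi(Z)|(\det\operatorname{Im}Z)^{k/2}\ll r^{k/2}e^{-2\pi tr}.$$
The invariant measure on $J\backslash\mathbb H_g$ is $r^{-g-1}dr$ times a finite measure. Since $k>2g$, the left side is integrable. By unfolding and the mean value inequality, the full series over $J\backslash\Gamma(N)$ converges absolutely and locally uniformly. So does its subseries $P$.

Thus $P$ is holomorphic and $\Gamma_V$-invariant. By (1) and (4), each term satisfies $c$ at all primitive vectors of $V$. Hence $P$ defines a germ of $\mathcal F_k(c)$.

Finally, $P_{v,t}=\sum_\gamma\Phi_{\gamma v,t}|\gamma$. Every form $T$ on $V$ that occurs in $\Phi$ has $T(v)=t$ and $T(w)\ge m$ for all primitive $w\in V$. In particular it is positive semidefinite. If $\gamma v\ne v$ and $T(\gamma v)=t$, then $\gamma v-v$ is a nonzero element of $N\Lambda\cap V$, so
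$$N^2m\le T(\gamma v-v)\le2T(\gamma v)+2T(v)=4t\le4Rm .$$
This contradicts $N^2>4R$. Only the trivial coset contributes, so $P_{v,t}=\Phi$.

Since $\Delta$ is transitive on the fibre of $\iota$, this shows that $\psi(P)$ is the germ of $h$. ∎

## 4. From polynomial growth to vanishing

In this section $g\ge2$ and $X=X_8$.

**Proposition 5.** *Let $\delta=\operatorname{cd}X$. If $\dim H^\delta(X,\omega^{-s})\le Cs^n$ for some $C$ and all integers $s\ge1$, then $\delta\le q$.*

*Proof.* On quasi-coherent sheaves, $H^\delta(X,-)$ is right exact and commutes with direct sums. Its linear dual therefore takes colimits to limits. Such a functor on a Grothendieck category is representable. So there are a quasi-coherent sheaf $\mathcal G$ and a functional $\operatorname{tr}:H^\delta(X,\mathcal G)\to\mathbb C$ inducing isomorphisms
$$\operatorname{Hom}(\mathcal M,\mathcal G)\cong H^\delta(X,\mathcal M)^*.\tag{5}$$
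By the definition of $\delta$, $\operatorname{tr}\ne0$.

**Step 1: $\mathcal G$ is a right module over the sheaf $\mathcal D$ of differential operators.** For $\mathbb C$-linear sheaf maps $\phi,\phi'$ into $\mathcal G$, write $\phi\sim\phi'$ if $\operatorname{tr}\circ H^\delta(\phi)=\operatorname{tr}\circ H^\delta(\phi')$. This relation is stable under precomposition. By (5), each class of maps from a quasi-coherent sheaf contains exactly one $\mathcal O$-linear map.

Give $\mathcal G\otimes_{\mathcal O}\mathcal D$ its right $\mathcal O$-module structure. Put $\epsilon(s\otimes P)=sP(1)$, and let $\nu$ be the $\mathcal O$-linear map with $\nu\sim\epsilon$. By uniqueness, $\nu(s\otimes1)=s$.

Define two maps $\mathcal G\otimes\mathcal D\otimes\mathcal D\to\mathcal G\otimes\mathcal D$ by
$$\mu(s\otimes P\otimes Q)=s\otimes PQ,\qquad\kappa(s\otimes P\otimes Q)=s\otimes(P\circ Q(1)).$$
Then
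$$\nu(\nu\otimes1)\sim\epsilon(\nu\otimes1)=\nu\kappa\sim\epsilon\kappa=\epsilon\mu\sim\nu\mu .$$
The two ends are $\mathcal O$-linear, hence equal. So $\nu$ is a right action of $\mathcal D$. Since $\epsilon$ vanishes on $\mathcal G\otimes T_X$, we also obtain
$$\operatorname{tr}\text{ vanishes on the image of }\ \nu:H^\delta(X,\mathcal G\otimes T_X)\to H^\delta(X,\mathcal G).\tag{6}$$

**Step 2: $\mathcal G$ is coherent on a dense open set.** Choose a nonzero cusp form $f$, of integral weight $a$, such that the affine set $U=\{f\neq0\}\subset X$ has étale coordinates $x_1,\dots,x_n$. Let $\partial_i$ be the dual vector fields. Then $M=\mathcal G(U)$ is a module over the Weyl algebra $\mathbb C[x_i,\partial_i]$.

The module $M$ is the increasing union of the subspaces
$$M_j=f^{-j}H^0(X,\mathcal G\otimes\omega^{aj})|_U .$$
By (5) and the hypothesis, $\dim M_j=O(j^n)$.

Choose $b\ge1$ such that all $f^bx_i$ and $f^{b-1}\partial_i$ extend regularly to $X$. In a local trivialization of $\omega$,
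$$f^{-j}\circ\partial_i\circ f^{j+b}=f^b\partial_i+(j+b)f^{b-1}\partial_i(f).$$
So this operator is a global section of $\omega^{-aj}\otimes\mathcal D\otimes\omega^{a(j+b)}$. It follows that $M_j\partial_i\subset M_{j+b}$ for all $j$. Likewise $M_jx_i\subset M_{j+b}$.

Thus $(M_{bj})_j$ is compatible with the Bernstein filtration and has growth $O(j^n)$. By Bernstein's lemma, a module with such a filtration is finitely generated and holonomic [Bj, Ch. 1]. A holonomic module is $\mathcal O$-coherent on a dense open set [HTT, §3.1]. Hence $M[1/u]$ is finite over $\mathbb C[x,1/u]$ for some nonzero polynomial $u$. This proves the claim.

**Step 3: $\mathcal G$ is coherent.** Let $S\subsetneq X$ be the complement of the largest open set on which $\mathcal G$ is coherent.

If $\phi:X'\to X$ is finite étale, then $\phi^*$ is right adjoint to $\phi_*$. So $\phi^*\mathcal G$ represents $H^\delta(X',-)^*$, and up to isomorphism it depends only on $X'$. Coherence is étale local, so $\phi^{-1}(S)$ also depends only on $X'$.

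Apply this to the two projections of each Hecke correspondence. The preimage of $S$ in $\mathbb H_g$ is then a proper closed subset invariant under $\mathrm{Sp}_{2g}(\mathbb Q)$. This group is dense in $\mathrm{Sp}_{2g}(\mathbb R)$, so $S$ is empty.

**Step 4: de Rham cohomology.** It follows that $\mathcal V=\mathcal G\otimes(\Omega_X^n)^{-1}$ is a vector bundle with integrable connection. Up to sign, the last differential of its de Rham complex is $\nu:\mathcal G\otimes T_X\to\mathcal G$.

The terms $E_1^{i,j}=H^j(X,\Omega^i\otimes\mathcal V)$ of the de Rham spectral sequence vanish for $i>n$ and for $j>\delta$. Therefore
$$H_{\rm dR}^{n+\delta}(X,\mathcal V)=\operatorname{coker}\big(H^\delta(X,\mathcal G\otimes T_X)\to H^\delta(X,\mathcal G)\big).$$
This group is nonzero by (6).

The connection has regular singularities. To see this, note that $X_8^*$ is normal and its boundary has codimension $g\ge2$. So every holomorphic section of an algebraic vector bundle on $X$ is algebraic: extend the bundle to a reflexive sheaf on $X_8^*$, extend the section across the boundary, and apply GAGA. By Deligne [De, II.5.9], $\mathcal V$ is analytically isomorphic to a regular connection. By what was just said, this isomorphism is algebraic.

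Deligne's comparison theorem [De, II.6.2] now gives a local system on $X(\mathbb C)$ with nonzero cohomology in degree $n+\delta$. By Borel and Serre [BS, §11.4], $\Gamma(8)$ has cohomological dimension $2n-g$. Hence $\delta\le n-g$. ∎

## 5. The induction

We prove the following two statements together.

**Van$(g)$.** For every $R\ge1$ there is $C=C(g,R)$ with this property. For all levels $N$, all $k\in\frac12\mathbb Z$, all $m\ge C(|k|+1)$, and all data $c$ of genus $g$ and level $N$ with spectrum in $[m,Rm]$,
$$H^i(X_N^*,\mathcal F_k(c))=0\qquad(i<g).$$

**Inj$(g)$.** With the same quantifiers, the natural map
$$H^i(X_N^*,\mathcal F_k(c))\to H^i(X_N^*,\mathcal F_k(m))\otimes W$$
is injective for $i<g$.

The constants must be independent of the level, because $N'$ in Proposition 4 depends on $t$.

Van$(1)$ follows from the valence formula: a modular form of weight $k$ whose indices at every cusp exceed $k/12$ is zero. Now let $g\ge2$ and assume Van$(g-1)$.

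### 5.1. Proof of Inj$(g)$

We may assume $m\ge1$ and, after raising the level, $N^2>8R$. Round $m$ and all eigenvalues up to $N^{-1}\mathbb Z$. This does not change the sheaves, and the spectrum now lies in $[m,2Rm]$.

Pass from the scalar datum $m$ on $W$ to $c$ through the data $\min(c_v,s_v)$. Here the cutoff $s_v\in N^{-1}\mathbb Z$ depends on the class $\pm v\bmod N$. It starts at $m$ and is raised by $1/N$, one class at a time.

Each nontrivial step satisfies the hypotheses of Proposition 4, with $2R$ in place of $R$. One takes $t=s_v$ and lets $p$ be the spectral projector onto $W(c_v>t)$. The resulting datum $c'$ has spectrum in $[m/(8R),2Rm]$.

Apply Van$(g-1)$ with ratio $16R^2$. If $m\ge C(|k|+1)$, with $C$ depending only on $g$ and $R$, then every successive quotient has no cohomology in degrees less than $g-1$. So every step is injective on $H^i$ for $i<g$. This proves Inj$(g)$.

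### 5.2. The upper bound and $q$-ampleness

Write $\overline X=\overline X_8$. Choose $d\ge1$ such that $B=8dD_8$ is Cartier, and put $L=\mathcal O(B)$. Then $\rho^*B=NdD_N$.

For $l\ge1$, the sheaf
$$\omega^k(-D_N-l\rho^*B)=K\otimes\omega^{k-g-1}\otimes\rho^*L^{-l}$$
has direct image $\mathcal F_k(dl+1/N)$ under $\pi$. Its higher direct images vanish by the relative Kawamata–Viehweg theorem for klt varieties [KMM, §1-2], since $\rho^*L^{-1}$ is $\pi$-ample. Serre duality gives
$$H^i\big(X_N^*,\mathcal F_k(dl+1/N)\big)\cong H^{n-i}\big(\overline X_N,\omega^{g+1-k}\otimes\rho^*L^l\big)^*,\tag{7}$$
compatibly with the natural maps as $l$ varies.

Apply Inj$(g)$ to scalar data, with $R=2$ and $N=8$. By (7) there is an integer $C_1$ such that
$$H^j(\overline X,\omega^{-s}\otimes L^l)\to H^j(\overline X,\omega^{-s}\otimes L^{l+1})\quad\text{is onto for } j>q,\ s\ge1,\ l\ge C_1s.\tag{8}$$
The direct limit over $l$ is $H^j(X,\omega^{-s})$. Hence, for $j>q$,
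$$\dim H^j(X,\omega^{-s})\le\dim H^j\big(\overline X,(\omega^{-1}\otimes L^{C_1})^s\big)=O(s^n).$$
The last estimate holds for powers of any line bundle on a projective variety of dimension $n$ [La, §1.2].

If $\operatorname{cd}X>q$, this contradicts Proposition 5. Therefore
$$\operatorname{cd}X\le q.\tag{9}$$

The direct limits of the systems (8) are thus zero. Their terms are finite-dimensional and their maps are eventually surjective. So for each $s\ge1$ and $j>q$, we have $H^j(\overline X,\omega^{-s}\otimes L^l)=0$ for $l\gg0$.

The bundle $A=\omega^a\otimes L^{-1}$ is ample for large $a$. Resolving a coherent sheaf by sums of negative powers of $A$ now shows that **$L$ is $q$-ample**.

### 5.3. Proof of Van$(g)$

Replace $A$ by a high power, so that it is very ample, and Koszul-ample in the sense of [To]. Totaro proved that in characteristic zero a $q$-ample line bundle on a projective variety is uniformly $q$-ample [To, §6]. This means that there is $\lambda>0$ with
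$$H^j(\overline X,L^l\otimes A^{-s})=0\qquad(j>q,\ s\ge1,\ l\ge\lambda s).$$

We use Castelnuovo–Mumford regularity with respect to $A$. Fix $r\ge1$ such that $\mathcal O_{\overline X}$ is $r$-regular. Let $\mathcal M$ be $s$-regular, with $s\ge1$. By Mumford's theorem [La, §1.8], the map $H^0(\mathcal M\otimes A^s)\otimes A^{-s}\to\mathcal M$ is surjective, and it is surjective on sections after twisting by $A^{s'}$ for $s'\ge s$. The long exact sequence then shows that its kernel is $(s+r)$-regular.

Iterating, we resolve $\mathcal M$ by sums of the bundles $A^{-s-ir}$, $i\ge0$. Hence
$$H^j(\overline X,\mathcal M\otimes L^l)=0\qquad(j>q,\ l\ge\lambda(s+nr)).\tag{10}$$

Take $\mathcal M=\rho_*\omega^{g+1-k}$. On $\overline X_N$, in additive notation,
$$(g+1-k)\omega+s\rho^*A-K=\rho^*\Big(sA-k\omega+\frac{1}{Nd}B\Big).$$
This class is ample for $s\ge C_2(|k|+1)$, with $C_2$ independent of $N$. By Kawamata–Viehweg vanishing, $\mathcal M\otimes A^s$ has no higher cohomology for such $s$. So $\mathcal M$ has regularity $O(|k|+1)$, uniformly in $N$.

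By (7) and (10), there is a constant $C_3$, depending only on $g$, such that
$$H^i\big(X_N^*,\mathcal F_k(dl+1/N)\big)=0\qquad(i<g,\ l\ge C_3(|k|+1)).\tag{11}$$

Finally, let $c$ have spectrum in $[m,Rm]$, with $m\ge C(|k|+1)$ and $C$ large in terms of $g$ and $R$. Choose $l$ such that $m_0=dl+1/N$ lies in $[m/2,m]$. By Inj$(g)$ with ratio $2R$, the group $H^i(\mathcal F_k(c))$ embeds in $H^i(\mathcal F_k(m_0))\otimes W$ for $i<g$. The latter group vanishes by (11).

This proves Van$(g)$ and completes the induction. ∎

## 6. Proofs of the main results

**Theorem 2.** Part (a) is Van$(g)$ for scalar data. Part (b) is clear for $g=1$. For $g\ge2$ it was proved at level 8 in §5.2, and it passes to level $N$ by the projection formula for $\rho$. ∎

**Theorem 1 over $\mathbb C$.** The case $g=1$ is clear, so let $g\ge2$. Cohomological dimension is invariant under finite surjective morphisms [Ha1, §1]. By commensurability it suffices to treat $X=X_8$. The upper bound is (9).

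For the lower bound we use a standard argument; compare [FP] for moduli of curves. By Borel–Serre duality, $H^{g^2}(X,\mathbb C)$ is the space of $\Gamma(8)$-coinvariants of the Steinberg module. This module is the top homology of the building of rational isotropic subspaces.

Reduction modulo 2 is a $\Gamma(8)$-invariant simplicial map to the building of $\mathrm{Sp}_{2g}(\mathbb F_2)$. It sends the standard apartment to the standard apartment, which is a nonzero top-dimensional cycle. So $H^{g^2}(X,\mathbb C)\ne0$. The algebraic de Rham spectral sequence gives $g^2\le n+\operatorname{cd}X$, that is, $\operatorname{cd}X\ge q$. ∎

**Theorem 1 in large characteristic.** Again let $g\ge2$. Fix $l\ge1$ with
$$H^{q+i}(\overline X,L^l\otimes A^{-n-i})=0\qquad(i\ge1).$$
Spread out $(\overline X,B,A)$ over a finitely generated subring of $\mathbb C$, so that the complement of $B$ is the moduli scheme of level 8. After localizing the ring, every geometric fibre is integral, $A$ is Koszul-ample on it, and these finitely many vanishings persist. All but finitely many primes $p$ occur as residue characteristics.

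On such a fibre, [To, Theorem 5.1] states that these vanishings imply
$$H^j(\mathcal M\otimes L^{lp^b})=0\qquad(j>q,\ b\gg0)$$
for every coherent $\mathcal M$. Passing to the limit over $b$, the complement of $B$ has cohomological dimension at most $q$. Hence so does $\mathcal A_g\otimes\overline{\mathbb F}_p$.

Equality holds because the locus of $p$-rank zero is complete and has dimension $q$ [Oo, Ko]. ∎

**Corollary 3.** Let $Y$ be smooth and projective of dimension $n$, and let $Z\subset Y$ be closed. By [Ha2, III.3.4], $\operatorname{cd}(Y\setminus Z)<s$ holds if and only if, for all vector bundles, restriction to the completion along $Z$ is bijective on $H^i$ for $i<n-s$ and injective for $i=n-s$. Take $s=q+1$. ∎
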